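\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Optimal Multicolor Ramsey-Type Graphs without Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Probabilistic constructions of Ramsey-type graphs must avoid super-polynomially many bad events. Haeupler, Saha and Srinivasan turned those based on the Lov\'asz Local Lemma into Monte Carlo algorithms, and observed that derandomization appears difficult in this regime. The published deterministic constructions are polynomially weaker than the probabilistic ones.

We close this gap in the exponent for an infinite family of problems. Fix a graph $F$ with at least one edge, an integer $k\ge1$ and $\eps>0$. We give a deterministic polynomial-time algorithm that builds $k$ graphs on $n$ common vertices, none with a larger clique than $F$, such that every set of $n^{1/(k+1)+\eps}$ vertices contains a copy of $F$ in one of them. The exponent $1/(k+1)$ is optimal for every $F$ and $k$, even for non-constructive proofs.

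In particular, for every number $k$ of triangle-free colors we obtain explicit colorings showing $R(3,\ldots,3,t)\ge t^{k+1-\eps}$, which makes the exponent in the theorem of Alon and R\"odl constructive. We also obtain explicit Erd\H{o}s--Rogers graphs with the optimal exponent, in any number of colors. The union bound over large vertex sets is replaced by a list-recovery theorem with side information, proved by the polynomial method.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Lower bounds on Ramsey numbers were among the first applications of the Lov\'asz Local Lemma (LLL) \cite{EL,Spencer}. These proofs have one bad event for every large set of vertices, which is too many for a direct use of the algorithm of Moser and Tardos \cite{MT}. Haeupler, Saha and Srinivasan \cite{HSS} showed that it is enough to resample a polynomial-sized core of the events, and so obtained efficient constructions of Ramsey-type graphs. Two difficulties remain:
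\begin{description}
\item[(a)] the algorithm is randomized, and derandomizations such as \cite{CGH} take time polynomial in the number of events, as is pointed out in \cite{HSS}; and
\item[(b)] no efficient way of checking its output is known.
\end{description}
A deterministic construction has neither difficulty, but the published ones lose a polynomial factor. Our main result avoids this loss for a family of problems that includes the multicolor triangle problem and the Erd\H{o}s--Rogers problem.

We write $K_s$ for the complete graph on $s$ vertices, $[k]$ for $\{1,\ldots,k\}$, and $\log$ for the logarithm to base $2$.

\begin{theorem}
\label{thm:main}
Fix a graph $F$ with clique number $\omega\ge2$, an integer $k\ge1$, and $\eps>0$. There is a deterministic algorithm that, given a sufficiently large $n$, outputs in time $O(n^{2+\eps})$ edge-disjoint graphs $G_1,\ldots,G_k$ on the vertex set $[n]$ such that:
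\begin{enumerate}
\item[(i)] for every $j$, the union of any $j$ of the graphs has clique number at most $\omega^j$; in particular, each $G_i$ is $K_{\omega+1}$-free;
\item[(ii)] every set of at least $n^{1/(k+1)+\eps}$ vertices contains a copy of $F$ in some $G_i$.
\end{enumerate}
\end{theorem}

We call the edges of $G_i$ the edges of \emph{color} $i$. No choice of $K_{\omega+1}$-free graphs $G_i$ can achieve an exponent below $1/(k+1)$ in (ii); see Lemma~\ref{lem:optimal}.

\subsection{Applications}
\label{sec:apps}

We summarize three applications; the formal statements are in Section~\ref{sec:ramsey}.

\smallskip\noindent
\emph{Multicolor Ramsey Numbers:}
Let $R_k(3;t)=R(3,\ldots,3,t)$ be the least $n$ such that every coloring of the edges of $K_n$ with $k+1$ colors has a triangle in one of the first $k$ colors or a $K_t$ in the last. For $k=1$ its order is $t^2/\log t$ \cite{AKS,Kim}. Alon and R\"odl \cite{AR} proved that $R_k(3;t)=t^{k+1+o(1)}$ for every fixed $k$, by overlaying randomly permuted copies of a pseudorandom graph; see \cite{ACM} for recent refinements. No published explicit construction that we know of attains this exponent for any $k$. Already for $k=1$, the published record is Alon's bound $\Omega(t^{3/2})$ from 1994 \cite{Alon,IM}. We attain the exponent $k+1-\eps$ for all $k$.

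\smallskip\noindent
\emph{Erd\H{o}s--Rogers Graphs:}
These are $K_s$-free graphs in which every large vertex set contains a $K_{s-1}$ \cite{ER}. Randomized constructions achieve this for all sets of size $n^{1/2+o(1)}$, which is optimal \cite{Wolfovitz,DRR,MSV}. Alon and Krivelevich \cite{AK} gave explicit graphs for sets of size $n^{1-\delta(s)}$, with some $\delta(s)>0$. We reach the optimal exponent deterministically, for any number of colors, and with any $K_s$-free graph of clique number $s-1$ in place of $K_{s-1}$.

\smallskip\noindent
\emph{Larger Cliques:}
For fixed $s$, Brada\v{c} \cite{Bradac} proved that $R(s,t)=t^{s-1+o(1)}$, following the case $s=4$ of Mattheus and Verstraete \cite{MV}. Explicit constructions are far behind \cite{AP,KPR,IM,KZS,Verbeken}. Ihringer and Mattheus \cite{IM} obtained the exponent $2.1-o(1)$ at $s=33$ and asked for small $s$ with an exponent above $2$. Part (i) gives the exponent $k+1-\eps$ at $s=2^k+1$, together with a multicolor version.

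\smallskip
We do not derandomize the general theorem of \cite{HSS}. Also, unlike the first two applications, the third is not optimal for $s\ge4$. For large $s$ we do not claim to improve on \cite{Verbeken}, and we do not settle the question of Alon and Pudl\'ak \cite{AP} whether an exponent $\Omega(s)$ can be achieved explicitly.

\subsection{Overview and Earlier Techniques}

The vertices are curves of degree at most $k$ in $\F_q^r$, so that $n=q^{(k+1)r}$. At each parameter value a curve has one of only $q^r=n^{1/(k+1)}$ positions. In a slightly larger vertex set, many curves must therefore meet. We place edges only between curves that meet, according to short \emph{labels} attached to the meeting point. Three things have to be shown.

First, a large vertex set must display many different labels at some meeting point (Section~\ref{sec:list}). The labels are symbols of a folded Reed--Solomon code, and the proof uses the Frobenius argument of Parvaresh and Vardy \cite{PV}, Guruswami and Rudra \cite{GR}, and Guruswami, Umans and Vadhan \cite{GUV}. We need a version in which the list of labels may depend arbitrarily on the meeting point. For this we add a Hilbert-function estimate in the spirit of Nie and Wang \cite{NW}.

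Second, three curves that meet pairwise at different points must not form a triangle. We delete edges to ensure this. Overlaying blow-ups and then deleting triangles is the approach of the randomized construction of Hefty, Horn, King and Pfender \cite{HHKP}. To keep the deleted pairs sparse we fix a quadratic invariant, as in Behrend's construction \cite{Behrend}. The edges on the labels come from placing a blow-up of $F$ on each line of a geometry without triangles, as in \cite{DR,Wolfovitz,MuV}. For $F=K_2$ this label graph is a version of a Cayley graph of Kopparty \cite{Kopparty}.

Third, when $k\ge2$, two curves can meet several times. We know that the labels are well distributed at one of the meeting points, but the construction cannot know which one. This is the main obstacle to the multicolor theorem. We give each possibility its own geometry, at its own scale, and color an edge by the number of meeting points at which the labels agree (Section~\ref{sec:construction}).

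\subsection{Preliminaries \& Algorithmic Framework}
\label{sec:framework}

Fix $F$ and $k$. By adding isolated vertices, we may assume that the vertex set of $F$ is an $\F_2$-vector space; let $f$ be its size. Let $d$ be an odd prime, to be chosen in terms of $k$ and $\eps$, and put
\[
r=d^2,\qquad N=(k+1)r,\qquad c=\lfloor d^{3/2}\rfloor+1,\qquad \ell=4d .
\]
Let $\theta^*=\binom{k+1}{2}$. The integers $\theta\in[\theta^*]$ are called \emph{types}. Put
\[
a_\theta=8k(8c+11)(9k)^{\theta-1},\qquad m=3a_{\theta^*}.
\]
Note that $m$ and $\ell$ are $O_k(r^{3/4})$. Let $g$ be the least integer of the form $2^i-1$ with $g\ge N$, and let $q$ be a power of $g+1$. Then $\F_q$ has characteristic $2$ and contains an element $\gamma$ of multiplicative order $g$. \emph{Throughout, $q$ is sufficiently large in terms of $F$, $k$ and $d$.} Put
\[
Q_\theta=q^{a_\theta},\qquad \zeta=q^{-4c-4},\qquad \eta=\zeta^2/q^2=q^{-8c-10}.
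\]
Since $1+2k(8c+10)\le a_\theta/4$ and $2k\sum_{\theta'<\theta}a_{\theta'}\le a_\theta/4$, every type $\theta$ satisfies
\begin{equation}
\label{eqn:scales}
q^{-1}\,\eta^{2k}\prod_{\theta'<\theta}Q_{\theta'}^{-2k}\ \ge\ Q_\theta^{-1/2}.
\end{equation}
We also have $\eta\ge Q_\theta^{-1/8}$.

The vertex set $V$ consists of the $q^N$ polynomials
\[
x(T)=x_0+x_1T+\cdots+x_kT^k,\qquad x_i\in\F_q^r .
\]
We call the elements of $\F_q$ \emph{seeds} and order them by their binary representations. The \emph{view} of $x$ at the seed $s$ is $x(s)\in\F_q^r$. Two distinct vertices have the same view at no more than $k$ seeds.

Let $w_x\in\F_q[T]$ be the polynomial of degree less than $N$ whose coefficients are the $N$ coordinates of $x$, in a fixed order. Let $\Sigma$ be the set of the $(q-1)/g$ nonzero $g$-th powers in $\F_q$. For $s\in\Sigma$, let $\tau_s$ be the first element of $\F_q$ with $\tau_s^g=s$. The \emph{label} of $x$ at $s$ is
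\[
b_s(x)=\bigl(w_x(\tau_s),\,w_x(\gamma\tau_s),\,\ldots,\,w_x(\gamma^{m-1}\tau_s)\bigr)\ \in\ Y:=\F_q^m .
\]
For $s\notin\Sigma$ we set $b_s(x)=0$.

A function on a finite set is \emph{$\delta$-spread} if it takes each value on at most a $\delta$ fraction of the set.

\section{List Recovery with Side Information}
\label{sec:list}

A \emph{fiber} of a set $S\subseteq V$ at the seed $s$ is a set of the form $\{x\in S:x(s)=u\}$. The following theorem deals with all large vertex sets at once.

\begin{theorem}
\label{thm:list}
Let $S\subseteq V$. Suppose that for every seed $s$, the vertices of each fiber of $S$ at $s$ have fewer than $q^{m-1}$ distinct labels at $s$. Then $|S|\le q^{r+m+1}$.
\end{theorem}

\begin{proof}
We show that every nonempty $S$ satisfying the hypothesis has a nonempty fiber with fewer than $q^m$ elements. This suffices: the hypothesis passes to subsets, so we can remove such fibers one at a time, and each of the $q^{r+1}$ pairs $(s,u)$ is used at most once.

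Put $D=g+rkg+mN$ and $h=\lfloor q/(2gD)\rfloor$. Then $q/h$ is bounded as $q$ grows, and
\begin{equation}
\label{eqn:degree}
hD<(q-1)/g.
\end{equation}
Let $\mathcal P=\{(s,x(s)):s\in\Sigma,\ x\in S\}\subseteq\F_q^{r+1}$. Among the monomials in $X=(X_0,\ldots,X_r)$ with all exponents below $h$, choose a maximal set $\mathcal B$ that is linearly independent on $\mathcal P$. The monomials with all exponents below $q$ span all functions on $\mathcal P$. Each of them is a monomial with exponents below $h$ times one of $\lceil q/h\rceil^{r+1}$ monomials whose exponents are multiples of $h$. Hence
\[
|\mathcal P|\le\lceil q/h\rceil^{r+1}|\mathcal B|.
\]

Consider polynomials
\[
R(X,Z)=\sum_{\mathbf i\in\{0,\ldots,h-1\}^m}R_{\mathbf i}(X)\,Z_0^{i_0}\cdots Z_{m-1}^{i_{m-1}},\qquad R_{\mathbf i}\in\operatorname{span}\mathcal B .
\]
They form a space of dimension $|\mathcal B|h^m$. There are fewer than $|\mathcal P|q^{m-1}$ triples $(s,x(s),b_s(x))$ with $s\in\Sigma$ and $x\in S$. For large $q$ we have $h^m\ge\lceil q/h\rceil^{r+1}q^{m-1}$, so some nonzero $R$ vanishes at all these triples.

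For $x\in S$, substituting the curve of $x$ into $R$ gives a polynomial in $T$ of degree at most $hD$ that vanishes at the $(q-1)/g$ distinct points $\tau_s$. By (\ref{eqn:degree}),
\begin{equation}
\label{eqn:identity}
R\bigl(T^g,\ x(T^g),\ w_x(T),\ w_x(\gamma T),\ldots,w_x(\gamma^{m-1}T)\bigr)=0\quad\text{in }\F_q[T].
\end{equation}

Some $R_{\mathbf i}$ is nonzero, and by the choice of $\mathcal B$ it is nonzero at a point of $\mathcal P$. So there is $y\in S$ for which $R_{\mathbf i}(T,y(T))$ is a nonzero polynomial; its degree is at most $hD$. There are $(q-1)/g$ seeds $s$ with $s^{(q-1)/g}=\gamma$. By (\ref{eqn:degree}), one of them satisfies $R_{\mathbf i}(s,y(s))\ne0$. Fix this $s$ and put $u=y(s)$.

Let $\vartheta$ be a root of $T^g-s$ in the algebraic closure of $\F_q$. Then $\vartheta^q=s^{(q-1)/g}\vartheta=\gamma\vartheta$. Thus $\vartheta$ has $g\ge N$ conjugates over $\F_q$, and $z_x:=w_x(\vartheta)$ determines $x$. Moreover $w_x(\gamma^i\vartheta)=z_x^{q^i}$. If $x\in S$ and $x(s)=u$, then evaluating (\ref{eqn:identity}) at $\vartheta$ shows that $z_x$ is a root of
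\[
R\bigl(s,\,u,\,z,\,z^q,\ldots,z^{q^{m-1}}\bigr)\in\F_q[z].
\]
Distinct vectors $\mathbf i$ give distinct powers of $z$, since $h\le q$. So this polynomial is nonzero, and its degree is less than $q^m$. The fiber of $S$ at $s$ that contains $y$ therefore has fewer than $q^m$ elements.
\end{proof}

\paragraph{Remarks}
\begin{itemize}
\item The hypothesis is used only at seeds in $\Sigma$, while the small fiber is found at a seed outside $\Sigma$. The identity (\ref{eqn:identity}) carries the information from one kind of seed to the other.
\item Nothing is assumed about how the views are distributed. This leaves us free to choose very structured views, which the next section exploits.
\end{itemize}

\section{Two Sparse Structures}
\label{sec:sparse}

\subsection{A bilinear map on the views}

Identify $\F_q^r$ with the polynomials in two variables $Z_1,Z_2$ of degree less than $d$ in each. For $u,v\in\F_q^r$, let $B(u,v)\in\F_q^\ell$ list the coefficients of $Z_1^iZ_2^j$ in the product $uv$, for the $4d$ pairs $0\le i,j<2d$ with $j\equiv i^2\pmod d$. The map $B$ is bilinear and symmetric. The next proof uses leading monomials, in the manner of Dvir and Shpilka \cite{DS}.

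\begin{lemma}
\label{lem:subspaces}
If $U,U'\subseteq\F_q^r$ are subspaces of dimension at least $c$, then $B(u,v)\ne0$ for some $u\in U$ and $v\in U'$.
\end{lemma}

\begin{proof}
Let $J,J'\subseteq\{0,\ldots,d-1\}^2$ be the sets of exponents of the lexicographic leading monomials of the nonzero elements of $U$ and $U'$. Each has at least $c$ elements. View them as subsets of $\F_d^2$. Every nontrivial character sum over the parabola $\{(i,i^2):i\in\F_d\}$ is zero or a quadratic Gauss sum, so it has modulus at most $\sqrt d$. By Fourier inversion and Parseval's identity, the number of pairs in $J\times J'$ whose sum lies on the parabola is at least
\[
|J||J'|/d-\sqrt{d\,|J||J'|}.
\]
This is positive since $c^2>d^3$. For the corresponding $u$ and $v$, the leading coefficient of $uv$ is a nonzero coordinate of $B(u,v)$.
\end{proof}

\begin{lemma}
\label{lem:rare}
Let $u,v$ be independent random vectors in $\F_q^r$, each taking any given value with probability at most $\zeta$. Then $\Pr[B(u,v)=z]\le q^{-3}$ for every $z\in\F_q^\ell$.
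\end{lemma}

\begin{proof}
Let $u_0,\ldots,u_c$ be independent copies of $u$, independent of $v$. By Jensen's inequality,
\[
\Pr[B(u,v)=z]^{c+1}\le\Pr[B(u_i,v)=z\text{ for all }i].
\]
The vectors $u_1-u_0,\ldots,u_c-u_0$ are linearly dependent with probability at most $c\,q^c\zeta$. If they are independent, then every $v$ that satisfies all the equations is annihilated under $B$ by their $c$-dimensional span. By Lemma~\ref{lem:subspaces}, such $v$ lie in a subspace of dimension less than $c$, which has probability at most $q^c\zeta$. Hence the right-hand side is at most $(c+1)q^c\zeta\le q^{-3(c+1)}$.
\end{proof}

\subsection{Lines in the label space}

Fix a type $\theta$, and write $Q=Q_\theta$ and $m'=m/a_\theta$, which is an integer and is at least $3$. Identify $Y$ with $\F_Q^{m'}$ by a fixed $\F_2$-linear bijection. For $y\in\F_Q^*$ put $v_y=(y,y^2,\ldots,y^{m'})$. A \emph{$\theta$-line} with \emph{direction} $y$ is a set $\beta+\F_Qv_y$. Two labels are \emph{$\theta$-collinear} if they are distinct and lie on a common $\theta$-line. The \emph{hash} $h_\theta(\beta)\in\F_Q^2$ consists of the first two coordinates of $\beta$.

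\begin{lemma}
\label{lem:geometry}
Two $\theta$-collinear labels lie on a unique $\theta$-line. Furthermore:
\begin{enumerate}
\item $\theta$-collinear labels have different hashes $h_\theta$;
\item if $\beta'$ and $\beta''$ are both $\theta$-collinear with $\beta$, and $h_\theta(\beta')=h_\theta(\beta'')$, then $\beta'=\beta''$;
\item three pairwise $\theta$-collinear labels lie on one $\theta$-line.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\lambda\ne0$, the first two coordinates $(\lambda y,\lambda y^2)$ of $\lambda v_y$ are nonzero and determine $y$ and $\lambda$. This gives uniqueness and parts 1 and 2. Any three distinct vectors $v_y$ are linearly independent, by Vandermonde's determinant. So $\lambda_1v_{y_1}+\lambda_2v_{y_2}+\lambda_3v_{y_3}=0$ with nonzero $\lambda_i$ forces $y_1=y_2=y_3$, which gives part 3.
\end{proof}

Fix a surjective $\F_2$-linear map $\pi$ from $\F_Q$ to the vertex set of $F$. We split each $\theta$-line with direction $y$ into $f$ \emph{parts}, indexed by the vertices of $F$: the label $\beta$ belongs to the part with index $\pi(\beta_1/y)$. The parts are cosets of $H_y=\{\lambda v_y:\lambda\in\ker\pi\}$. Two parts of a line are \emph{adjacent} if their indices are adjacent in $F$.

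Finally, we partition the directions $\F_Q^*$ into sets $\Lambda_{\theta,I}$, one for each $I\subseteq[k]$, according to their first $k$ bits. Each of these sets has at least $Q/2^{k+1}$ elements.

\begin{lemma}
\label{lem:goodline}
Let $I\subseteq[k]$, let $A\subseteq Y$ have density $\mu=|A|/|Y|\ge Q^{-1/2}$, and let $\Phi$ be a family of at most $q$ functions on $A$, each $\eta$-spread. Then there is a $\theta$-line with direction in $\Lambda_{\theta,I}$ such that, for each of its parts $P$, the set $A\cap P$ is nonempty and every function in $\Phi$ is $\zeta$-spread on $A\cap P$.
\end{lemma}

\begin{proof}
Choose $y\in\Lambda_{\theta,I}$ and $\beta\in Y$ uniformly, and let $P=\beta+H_y$. For $A'\subseteq Y$ write $\nu(A')=|A'\cap P|/|P|$ and $\mu(A')=|A'|/|Y|$, so that $\E\,\nu(A')=\mu(A')$.

The characters of $Y$ are $\beta\mapsto(-1)^{\mathrm{Tr}\langle\xi,\beta\rangle}$ with $\xi\in\F_Q^{m'}$. Such a character is trivial on $H_y$ exactly when $\langle\xi,v_y\rangle$ lies in the annihilator of $\ker\pi$, which has $f$ elements. For $\xi\ne0$, the expression $\langle\xi,v_y\rangle$ is a nonconstant polynomial in $y$ of degree at most $m'$. So the character is trivial on $H_y$ with probability at most
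\[
\kappa:=2^{k+1}fm'/Q\le Q^{-5/8}\le\eta\mu .
\]
For fixed $y$, the mean of $\nu(A')^2$ is the sum of the squared Fourier coefficients of the indicator of $A'$ over the characters trivial on $H_y$. By Parseval's identity,
\begin{equation}
\label{eqn:mixing}
\E\,\nu(A')^2\le\mu(A')^2+\kappa\,\mu(A').
\end{equation}

Chebyshev's inequality now gives $\Pr[\nu(A)<\mu/2]\le4\kappa/\mu\le4\eta$. Let
\[
Z=\sum_{\phi\in\Phi}\sum_v\nu(\phi^{-1}(v))^2 .
\]
By (\ref{eqn:mixing}) and spreadness, $\E Z\le q(\eta\mu^2+\kappa\mu)\le2q\eta\mu^2$. Hence $\Pr[Z>8fq\eta\mu^2]\le1/(4f)$.

Call $P$ good if $\nu(A)\ge\mu/2$ and $Z\le8fq\eta\mu^2$. The probability that $P$ is not good is less than $1/f$. Since $P$ is a uniformly random part of a random line, some line with direction in $\Lambda_{\theta,I}$ has only good parts. On a good part, each value of each $\phi\in\Phi$ occupies at most a fraction
\[
\sqrt Z/\nu(A)\le\sqrt{32fq\eta}=\zeta\sqrt{32f/q}\le\zeta
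\]
of $A\cap P$.
\end{proof}

\section{The Construction}
\label{sec:construction}

For $x\in V$, let $\Gamma_x$ be the function $(s,s')\mapsto B(x(s),x(s'))$ on $\F_q^2$. It is determined by the vectors $B(x_i,x_j)$, so there are at most $q^{(k+1)^2\ell}$ possibilities for $\Gamma_x$. The \emph{kernel} of two distinct vertices is
\[
W(x,y)=\{s\in\F_q:x(s)=y(s)\}.
\]

\begin{definition}
\textbf{(Clean pairs)} A pair of distinct vertices $x,y$ is \emph{clean} if $\Gamma_x=\Gamma_y$ and
\[
B(x(s),y(s'))\ne\Gamma_x(s,s')\qquad\text{for all }s,s'\notin W(x,y).
\]
\end{definition}

This condition is symmetric in $x$ and $y$, because $B$ is symmetric.

\begin{definition}
\label{def:edge}
\textbf{(Edges)} Let $x,y$ be a clean pair with kernel $W=\{s_1<\cdots<s_j\}$, where $1\le j\le k$. Its \emph{pattern} is
\[
I=\{i\in[j]:b_{s_i}(x)=b_{s_i}(y)\}.
\]
For $p\in[j]$, the pair is an \emph{edge} of \emph{type} $\theta=\binom j2+p$ with \emph{active seed} $s_p$ if:
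\begin{enumerate}
\item[(E1)] $h_{\theta'}(b_s(x))=h_{\theta'}(b_s(y))$ for all $s\in W$ and all $\theta'<\theta$;
\item[(E2)] $b_{s_p}(x)$ and $b_{s_p}(y)$ lie in adjacent parts of a $\theta$-line with direction in $\Lambda_{\theta,I}$.
\end{enumerate}
The \emph{color} of this edge is $|I|+1$, and $G_i$ is the graph of the edges of color $i$.
\end{definition}

By (E2), the labels at the active seed are distinct. Hence $p\notin I$, and the color lies in $[k]$. The type determines $j$ and $p$, and a larger kernel means a larger type. By (E1) and part 1 of Lemma~\ref{lem:geometry}, an edge has only one type.

\subsection{There are no large cliques}

\begin{lemma}
\label{lem:kernels}
If all three pairs among $x,y,z$ are clean, then at least two of their kernels equal the intersection $W_0$ of all three kernels.
\end{lemma}

\begin{proof}
Any two of the kernels intersect exactly in $W_0$. For $s\in W(x,z)$ and $s'\in W(y,z)$ we have
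\[
B(x(s),y(s'))=B(z(s),z(s'))=\Gamma_z(s,s')=\Gamma_x(s,s').
\]
Since $x,y$ is clean, $s$ or $s'$ lies in $W(x,y)$. Therefore $W(x,z)$ or $W(y,z)$ is contained in $W(x,y)$, and so equals $W_0$. The same holds with the three vertices permuted. Thus among any two of the kernels, at least one equals $W_0$.
\end{proof}

\begin{lemma}
\label{lem:triangle}
Consider a triangle in $G_1\cup\cdots\cup G_k$, and let $\theta$ be the smallest type of its edges. At least two of its edges have type $\theta$, and all its edges of type $\theta$ have the same active seed $s$ and the same color. Furthermore:
\begin{enumerate}
\item if all three edges have type $\theta$, then the three labels at $s$ lie on one $\theta$-line;
\item otherwise, the remaining edge has a strictly larger color.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge of type $\theta$ has a kernel of minimum size among the three. By Lemma~\ref{lem:kernels}, this kernel is $W_0$. So all edges of type $\theta$ have the same kernel and the same active seed $s$, and $s$ belongs to all three kernels.

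Consider the value $h_\theta(b_s(\cdot))$ on the three vertices. It differs across an edge of type $\theta$, by (E2) and part 1 of Lemma~\ref{lem:geometry}. It is equal across an edge of larger type, by (E1). Hence the triangle cannot have exactly one edge of type $\theta$.

If all three edges have type $\theta$, then the three labels lie on one $\theta$-line, by part 3 of Lemma~\ref{lem:geometry}. The direction of this line determines the pattern by (E2), so the three colors agree.

Otherwise, let $xy$ and $xz$ have type $\theta$ and let $yz$ have larger type. Then $b_s(y)$ and $b_s(z)$ are both $\theta$-collinear with $b_s(x)$, and they have the same hash $h_\theta$. By part 2 of Lemma~\ref{lem:geometry}, $b_s(y)=b_s(z)$. So $xy$ and $xz$ use the same line, and therefore have the same pattern $I$ and the same color $|I|+1$. At each of the $|I|$ seeds of $W_0$ indexed by $I$, the labels of $y$ and $z$ both equal that of $x$. They also agree with each other at $s$, which is not one of these seeds. As $W_0\subseteq W(y,z)$, the color of $yz$ is at least $|I|+2$.
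\end{proof}

\begin{theorem}
\label{thm:cliques}
A clique of $G_1\cup\cdots\cup G_k$ whose edges use at most $j$ colors has at most $\omega^j$ vertices.
\end{theorem}

\begin{proof}
First suppose that all edges of the clique have the same type. Any two edges that share a vertex lie in a triangle. By Lemma~\ref{lem:triangle}, all edges have the same active seed and use the same line. The labels of the vertices at this seed lie in pairwise adjacent parts of the line, so there are at most $\omega$ vertices.

For the general case we use induction on $j$; the case $j=0$ is trivial. Take a clique with at least one edge, and let $\theta$ be the smallest type in it. Call two of its vertices equivalent if they are equal or are joined by an edge of type larger than $\theta$. This is an equivalence relation, since no triangle has exactly one edge of type $\theta$. There are at least two classes. Choosing one vertex from each gives a clique with all edges of type $\theta$, so there are at most $\omega$ classes.

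The edges between classes form a connected graph, and by Lemma~\ref{lem:triangle} any two of them that share a vertex have the same color. So they all have one color. An edge inside a class forms a triangle with any vertex of another class, and therefore has a larger color. Thus each class uses at most $j-1$ colors and has at most $\omega^{j-1}$ vertices.
\end{proof}

\subsection{Every large set contains a copy of $F$}

\begin{lemma}
\label{lem:local}
Let $s$ be a seed, and let $U_0\subseteq V$ be a set of at least $q^{m-1}$ vertices that have the same function $\Gamma_x$, the same view at $s$, and pairwise distinct labels at $s$. Then $U_0$ contains a copy of $F$ in some $G_i$.
\end{lemma}

\begin{proof}
We first pass to a subset on which each relevant function is either constant or spread. We maintain a set $U\subseteq U_0$, a set $W\ni s$ of seeds at which the view is constant on $U$, and a set $W^*\subseteq W$ of seeds at which the label is constant on $U$. Initially $U=U_0$, $W=\{s\}$ and $W^*=\emptyset$. Repeat the following steps.
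\begin{enumerate}
\item Let $p$ be the position of $s$ in $W$, and let $\theta=\binom{|W|}2+p$. Replace $U$ by a largest subset on which $h_{\theta'}(b_{s'}(\cdot))$ is constant for all $s'\in W$ and all $\theta'<\theta$.
\item If the view at some $s'\notin W$ is not $\eta$-spread on $U$, restrict $U$ to its most frequent value and add $s'$ to $W$. Otherwise, if the label at some $s'\in W\setminus W^*$ is not $\eta$-spread on $U$, restrict $U$ to its most frequent value and add $s'$ to $W^*$. Otherwise, stop.
\end{enumerate}

We claim that $|W|\le k$ throughout. Consider the process up to and including the moment, if there is one, at which $|W|$ becomes $k+1$. The type $\theta$ never decreases. Step 2 restricts $U$ at most $2k$ times, each time keeping more than an $\eta$ fraction. Step 1 involves at most $k$ seeds. A hash $h_{\theta'}(b_{s'}(\cdot))$ takes at most $Q_{\theta'}^2$ values, and it stays constant once it has been made constant. So (\ref{eqn:scales}) gives
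\begin{equation}
\label{eqn:density}
|U|\ \ge\ q^{m-1}\eta^{2k}\prod_{\theta'<\theta}Q_{\theta'}^{-2k}\ \ge\ q^m\,Q_\theta^{-1/2},
\end{equation}
where $\theta$ is the type last used in Step 1. In particular $U$ has two distinct vertices, and their views agree at no more than $k$ seeds. This proves the claim, and shows that the process stops. It also shows that $s\notin W^*$, since the labels at $s$ are distinct.

Consider the final $U$, $W$, $W^*$ and $\theta$. Let $I$ be the set of positions in $W$ of the seeds of $W^*$. Identify $U$ with the set $A\subseteq Y$ of its labels at $s$. By (\ref{eqn:density}), $A$ has density at least $Q_\theta^{-1/2}$. Let $\Phi$ consist of the views at the seeds outside $W$ and the labels at the seeds of $W\setminus W^*$. These are at most $q$ functions, and each is $\eta$-spread because the process has stopped.

Take the line given by Lemma~\ref{lem:goodline}. For each of its $f$ parts $P$, choose a vertex of $A\cap P$ uniformly and independently. Let $x$ and $y$ be two of the chosen vertices.
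\begin{itemize}
\item The probability that some function in $\Phi$ agrees on $x$ and $y$ is at most $q\zeta$.
\item For $s',s''\notin W$, the vectors $x(s')$ and $y(s'')$ satisfy the hypothesis of Lemma~\ref{lem:rare}. The function $\Gamma_x$ is the same for all vertices of $U$. So the probability that $B(x(s'),y(s''))=\Gamma_x(s',s'')$ for some $s',s''\notin W$ is at most $q^2\cdot q^{-3}$.
\end{itemize}
Since $\binom f2(q\zeta+1/q)<1$, there is a choice in which none of these events occurs for any pair.

Every pair of chosen vertices then has kernel exactly $W$ and pattern exactly $I$, and is clean. It satisfies (E1) by Step 1. If the two vertices come from adjacent parts, it also satisfies (E2) with active seed $s$. The chosen vertices therefore contain a copy of $F$ in $G_{|I|+1}$.
\end{proof}

\begin{theorem}
\label{thm:large}
Every set of more than $q^{\,r+m+1+(k+1)^2\ell}$ vertices contains a copy of $F$ in some $G_i$.
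\end{theorem}

\begin{proof}
Such a set has a subset $S$ of more than $q^{r+m+1}$ vertices with the same function $\Gamma_x$. By Theorem~\ref{thm:list}, some fiber of $S$ at some seed $s$ has at least $q^{m-1}$ distinct labels at $s$. Keep one vertex for each of these labels and apply Lemma~\ref{lem:local}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<1$. Since $m$ and $\ell$ are $O_k(r^{3/4})$, we can fix the prime $d$ so that
\[
m+1+(k+1)^2\ell\le\eps r/2 .
\]
Given $n$, let $q$ be the least power of $g+1$ with $q^N\ge n$. Then $q^N=O(n)$. Output the restrictions of $G_1,\ldots,G_k$ to the first $n$ vertices of $V$.

Property (i) is Theorem~\ref{thm:cliques}. For (ii), the threshold in Theorem~\ref{thm:large} is at most
\[
q^{r(1+\eps/2)}=O\bigl(n^{(1+\eps/2)/(k+1)}\bigr),
\]
which is less than $n^{1/(k+1)+\eps}$ for large $n$.

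All the fields involved can be constructed deterministically in time polynomial in $\log q$ \cite{Shoup}. For a given pair of vertices, we check Definition~\ref{def:edge} by running through all seeds and all pairs of seeds. This takes $O(q^2)$ field operations. Our choice of $d$ gives $2/N\le\eps/2$, so the time per pair is $O(n^\eps)$.
\end{proof}

\paragraph{Remarks}
\begin{itemize}
\item For fixed $F$, $k$ and $\eps$, the color of a single pair can be computed in time polynomial in $\log n$. The kernel and the elements $\gamma$ and $\tau_s$ are found by root-finding, which takes deterministic polynomial time in characteristic $2$. Cleanliness is a question about the solvability over $\F_q$ of a system of bounded degree in three variables: $s$, $s'$, and an inverse of $\prod_{w\in W}(s-w)(s'-w)$. For a fixed number of variables, Kayal \cite{Kayal} decides such questions deterministically in time polynomial in the degree, the number of equations and $\log q$.
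\item All lower bounds required of $q$ are computable from $F$, $k$ and $d$. Letting $d$ grow slowly enough with $n$ therefore replaces $\eps$ by $o(1)$ in Theorem~\ref{thm:main}.
\item For $k=1$ there is only one type and one pattern, and (E1) is empty. The scales $Q_\theta$, the hashes and the sets $\Lambda_{\theta,I}$ are needed only for several colors.
\end{itemize}

\section{Ramsey-type Bounds}
\label{sec:ramsey}

We first record that the exponent in Theorem~\ref{thm:main} is best possible. The argument is the usual neighborhood induction.

\begin{lemma}
\label{lem:optimal}
Let $F$ have clique number $\omega\ge2$, and let $G_1,\ldots,G_k$ be $K_{\omega+1}$-free graphs on $n$ common vertices. If every set of $t$ vertices contains a copy of $F$ in some $G_i$, then $n<k!\,t^{k+1}$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ there is no set of $t$ vertices, so $n<t$. Let $k\ge1$. The neighborhood of a vertex in $G_i$ contains no $K_\omega$ of $G_i$, and hence no copy of $F$ in $G_i$. So the other $k-1$ graphs satisfy the hypothesis on this neighborhood, which therefore has fewer than $(k-1)!\,t^k$ vertices. Thus $G_1\cup\cdots\cup G_k$ has maximum degree less than $k!\,t^k$, and has an independent set of size at least $n/(k!\,t^k)$. This size must be less than $t$.
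\end{proof}

In the corollaries, all parameters other than $n$ and $t$ are fixed, and $n$ and $t$ are sufficiently large.

\begin{corollary}
For every $k\ge1$ and $\eps>0$, a deterministic polynomial-time algorithm colors the edges of a complete graph on at least $t^{k+1-\eps}$ vertices with $k+1$ colors, so that there is no triangle in any of the first $k$ colors and no $K_t$ in the last. The exponent $k+1$ is optimal.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $F=K_2$ and a small enough value of its parameter $\eps$. Give the last color to all pairs that are not edges of any $G_i$. Optimality is Lemma~\ref{lem:optimal}.
\end{proof}

\begin{corollary}
For every $s\ge3$, $k\ge1$ and $\eps>0$, a deterministic polynomial-time algorithm constructs $k$ edge-disjoint $K_s$-free graphs on $n$ vertices such that every set of $n^{1/(k+1)+\eps}$ vertices contains a $K_{s-1}$ in one of them. The exponent $1/(k+1)$ is optimal.
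\end{corollary}

\begin{proof}
Take $F=K_{s-1}$ in Theorem~\ref{thm:main} and Lemma~\ref{lem:optimal}.
\end{proof}

For example, $s=4$ and $k=1$ give explicit $K_4$-free graphs in which every $n^{1/2+\eps}$ vertices span a triangle. The randomized construction of Krivelevich \cite{Kriv}, which is the model example of a general Ramsey-type graph in \cite{HSS}, has exponent $3/5$.

\begin{corollary}
Let $s_1,\ldots,s_p\ge3$, let $k=\sum_i\lfloor\log(s_i-1)\rfloor$, and let $\eps>0$. A deterministic polynomial-time algorithm constructs colorings showing
\[
R(s_1,\ldots,s_p,t)\ge t^{k+1-\eps}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $F=K_2$ and a small enough value of its parameter $\eps$. Merge the $k$ colors into $p$ groups, the $i$-th of size $\lfloor\log(s_i-1)\rfloor$. By part (i), the $i$-th group has clique number at most $s_i-1$. Give the last color to the remaining pairs.
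\end{proof}

\end{document}
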